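\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\M}{\overline{\operatorname{M}}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\mc}[1]{\mathcal{#1}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{Murphy's law for nef divisors on $\M_{0,n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The nef cones of the moduli spaces $\M_{0,n}$ of stable $n$-pointed rational curves are shown to be universal in characteristic zero. For every projective variety $Y$ over $\overline{\QQ}$, of any dimension, there is an $n$ such that the nef cone of $Y$ is a projection of a linear section of the nef cone of $\M_{0,n}$, and the Mori cone of $Y$ is a linear image of a face of the Mori cone of $\M_{0,n}$. The nef divisors obtained also extend to $\M_g$ for suitable $g$. The proof starts from Alexeev's theorem that the F-conjecture is false, and uses only its statement.
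\end{abstract}

\maketitle

\section*{introduction and background}

Morphisms from $\M_{0,n}$ to projective varieties are given by basepoint free divisors, and these lie in the nef cone. The F-conjecture \cite{KM,GKM} predicted that this cone is cut out by finitely many inequalities, one for each one-dimensional boundary stratum, or F-curve. Conformal blocks \cite{Fakh} and the Gromov-Witten classes of Belkale and Gibney \cite{BG} supply large families of basepoint free divisors, and one would like such constructions to account for the whole cone.

Alexeev \cite{Ale} has disproved the F-conjecture. His theorem leaves open whether a longer list of inequalities would work, and whether every nef divisor has a basepoint free multiple. Here we show that the nef cones of the spaces $\M_{0,n}$ are as complicated as those of all projective varieties over $\overline{\QQ}$.

\begin{theorem}\label{Main}
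Let $Y$ be a projective variety over $\overline{\QQ}$. There are an integer $n$, a subvariety $Z\subset\M_{0,n}$, a generically finite surjection $\nu:Z\to Y$, a nef divisor $P$ on $\M_{0,n}$, and a linear map $L\mapsto D_L$ from $N^1(Y)_{\RR}$ to $N^1(\M_{0,n})_{\RR}$, defined over $\QQ$, with the following properties.
\begin{enumerate}
\item $P|_Z\equiv0$ and $D_L|_Z\equiv\nu^*L$.
\item For a suitable norm on $N^1(Y)_{\RR}$ and every $N\ge\|L\|$,
$$L\text{ is nef on }Y\iff D_L+NP\text{ is nef on }\M_{0,n}.$$
\item The transpose of $L\mapsto D_L$ maps the face $\NE(\M_{0,n})\cap P^{\perp}$ onto $\NE(Y)$.
\end{enumerate}
\end{theorem}

One value of $n$ serves for the entire nef cone of $Y$, including its boundary. The conclusions persist over any algebraically closed field of characteristic zero, since the cones do not change. The next result carries the divisors $D_L+NP$ to moduli of unpointed curves.

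\begin{theorem}\label{Genus}
For every $n\ge4$ there are a genus $g$ and a finite morphism $\M_{0,n}\to\M_g$ such that every nef $\QQ$-divisor on $\M_{0,n}$ is the pullback of a nef $\QQ$-divisor on $\M_g$.
\end{theorem}

In Section \ref{Examples} we draw some consequences. For large $n$, the nef cone of $\M_{0,n}$ is not semialgebraic, and it contains divisors with no basepoint free multiple. Rational line segments leave these cones at algebraic points of arbitrarily large degree.

The basic construction is to use rational functions on $Y$ as marked points, and to encode the equations of $Y$ by requiring certain cross-ratios to be constant. This is a numerical condition on curves in $\M_{0,n}$. However, it also holds whenever two of the four points collide, and so the encoding has many spurious solutions. Most of the work goes into excluding them.

In Proposition \ref{Constant}, we deduce from the failure of the F-conjecture that there is an extremal ray along which some cross-ratio is constant and cannot degenerate. In Section \ref{Maps} we show that a bounded amount of nondegeneracy forces a solution to respect addition and multiplication. These facts are combined in Proposition \ref{Detect} to build one special nef divisor. Its pullbacks give the divisor $P$ in Section \ref{Universal}.

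\begin{remark}
Encoding equations by incidences goes back to von Staudt, and underlies the universality theorems of Mn\"ev \cite{Mn} and Vakil \cite{Vak}. Castravet and Tevelev \cite{CT12} found rigid curves in fibers of products of forgetful maps. Lists of rational functions, their colorings, and the use of constant cross-ratios appear in \cite{Ale}. Section \ref{Maps} is in the spirit of the theorems of Hua \cite{Hua} and Carter and Vogt \cite{CV}. The proof of Theorem \ref{Genus} adapts the method of Fedorchuk and Mellit \cite{FM} for F-nef divisors. The pathologies of $\M_{0,n}$ in \cite{CT15,CLTU} concern its Cox ring and effective cone. Nef divisors that are not semiample were found in higher genus by Keel \cite{Keel}.
\end{remark}

\subsection{Results used}\label{Used}
Besides standard facts on $\M_{0,n}$ and on ampleness, we use the following. The geometric statements are in characteristic zero.
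\begin{enumerate}
\item[(R1)] For some $n$, the F-curves do not generate $\NE(\M_{0,n})$ \cite[Corollary 1.2]{Ale}.
\item[(R2)] For $m\le11$, an $S_m$-invariant divisor on $\M_{0,m}$ that is nonnegative on F-curves is nef \cite{KM}; see also \cite{FM}.
\item[(R3)] A $4$-transitive subgroup of $S_m$ with $m\le10$ contains the alternating group \cite{DM}.
\item[(R4)] A divisor on a projective variety that is nonnegative on all curves not contained in some proper closed subset is pseudoeffective \cite{BDPP}.
\item[(R5)] A surjection $Z\to Y$ of projective varieties maps $\NE(Z)$ onto $\NE(Y)$ \cite{FL}.
\item[(R6)] Let $\M_{0,g}\to\M_g$ attach a fixed curve of genus one at each marked point. Every $S_g$-invariant nef $\QQ$-divisor on $\M_{0,g}$ is the pullback of a nef $\QQ$-divisor on $\M_g$ \cite{GKM}.
\end{enumerate}

\subsection{Preliminaries on configurations}\label{Prelim}
Put $k=\overline{\QQ}$. For a finite set $I$, write $\M_I=\M_{0,I}$ and $\NE(I)=\NE(\M_I)$, with $\M_I$ a point if $|I|\le3$. A \emph{quartet} is a four-element subset $Q\subset I$. Let $H_Q$ be the pullback of a point under $\M_I\to\M_Q\cong\PP^1$. These are the simplest Gromov-Witten divisors of \cite{BG}, and $A=\sum_QH_Q$ is ample.

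A map of finite sets $\kappa:I\to J$ gives a morphism $\M_J\to\M_I$. One forgets the points outside $\kappa(I)$, and replaces each remaining point $j$ by a fixed tail marked by $\kappa^{-1}(j)$. The morphism is taken to be constant if $|\kappa(I)|\le3$. Write $\kappa^\sharp:\NE(J)\to\NE(I)$ for the pushforward. It takes the F-curve of a partition to the F-curve of the inverse image partition, or to zero if a part becomes empty. Hence $(\kappa\iota)^\sharp=\iota^\sharp\kappa^\sharp$.

The cross-ratio of $(a,b,c,d)$ is the coordinate of $d$ when $(a,b,c)=(\infty,0,1)$. We write $T_\lambda(a,b,c)$ for the point with coordinate $\lambda$.

\begin{definition}
A \emph{configuration} on $I$ is a map $x:I\to\PP^1(K)$, not necessarily injective, where $K$ is the function field of a smooth projective curve $B$ over $k$. A quartet is \emph{moving} if its four values are distinct and their cross-ratio is not in $k$. Otherwise it is \emph{still}.
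\end{definition}

The set $J$ of values of $x$ defines a morphism $B\to\M_J$, and so a class $[x]=\kappa^\sharp[B]\in\NE(I)$, where $\kappa:I\to J$ is given by $x$. We use four facts.
\begin{enumerate}
\item[(P1)] One has $[x\iota]=\iota^\sharp[x]$. The number $H_Q\cdot[x]$ is the degree of the cross-ratio if $Q$ is moving, and is zero otherwise. The class $[x]$ is unchanged by $\PGL_2(K)$ and by Galois conjugation. A finite extension of $K$ multiplies it by the degree. If $\infty,0,1$ are values of $x$, then $A\cdot[x]\le c\max_i\deg x(i)$, with $c$ depending only on $|I|$.
\item[(P2)] Let $C\subset\M_I$ be a curve. Contracting the stable curve over $k(C)$ onto a component $v$ gives a configuration $x^v$, and $[C]=\sum_v[x^v]$. Indeed, the Picard group of a closed stratum is the sum of those of its factors.
\item[(P3)] Let $\Phi$ be a set of quartets. The face of $\NE(I)$ on which all $H_Q$ with $Q\in\Phi$ vanish is the closed cone generated by the \emph{$\Phi$-still} configurations, meaning those in which every $Q\in\Phi$ is still. Indeed, by (P2) and the relative Kleiman criterion, a divisor positive on the nonzero elements of the latter cone becomes ample after adding a multiple of $\sum_{Q\in\Phi}H_Q$.
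\item[(P4)] Say that configurations $x_\ell$ \emph{tend to} $\beta\ne0$ if the rays through $[x_\ell]$ converge to the ray through $\beta$. If $\beta$ is extremal in the closed cone generated by a set of configurations, then some sequence from that set tends to $\beta$.
\end{enumerate}

\section{Extremal rays with a constant cross-ratio}\label{Rays}

Here we turn (R1) into a statement about constant cross-ratios. Let $\mc B(I)$ be the sum of the cones $\kappa^\sharp\NE(J)$, taken over surjections $\kappa:I\to J$ that are not injective. For such $\kappa$ the linear map $\kappa^\sharp$ is injective, so $\mc B(I)$ is closed. It contains $\kappa^\sharp\NE(J)$ for every noninjective $\kappa$. In particular, it contains the classes of noninjective configurations and of curves in the boundary.

\begin{definition}
A nonzero class spanning an extremal ray of $\NE(I)$ is \emph{essential} if it does not lie in $\mc B(I)$.
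\end{definition}

By induction on $|I|$, every extremal class is $\kappa^\sharp\beta$ with $\kappa$ surjective and $\beta$ essential. Configurations tending to an essential class are eventually injective.

\begin{proposition}\label{Constant}
There are $m\ge5$, a number $\lambda\in k\setminus\{0,1\}$, an essential class $\beta\in\NE([m])$ with $H_{1235}\cdot\beta>0$, and configurations $z_\ell$ tending to $\beta$ whose first four values are $\infty,0,1,\lambda$.
\end{proposition}

The proof relies on two lemmas.

\begin{lemma}\label{Lift}
Let $z_\ell$ tend to an extremal class $\beta\in\NE([m])$. Let $x_\ell$ be $\Phi$-still configurations on $I$, and let $\iota_j:[m]\to I$ be finitely many maps such that each $[x_\ell\iota_j]$ is a multiple of $[z_\ell]$. Suppose that $0<A\cdot[x_\ell]\le c\,H_{Q_0}\cdot[x_\ell]$ for a fixed quartet $Q_0$ and constant $c$. Then there is an extremal class $\alpha\in\NE(I)$ with
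$$H_{Q_0}\cdot\alpha>0,\qquad H_Q\cdot\alpha=0\ \ (Q\in\Phi),\qquad \iota_j^\sharp\alpha\in\RR_{\ge0}\beta\ \text{ for all }j.$$
\end{lemma}

\begin{proof}
A limit point of $[x_\ell]/(A\cdot[x_\ell])$ has the three displayed properties. Write it as a sum of extremal classes. Every summand has the last two properties, because $H_Q$ is nef and $\beta$ is extremal. At least one summand has the first.
\end{proof}

\begin{lemma}\label{Zero}
Some essential class has degree zero on some $H_Q$.
\end{lemma}

\begin{proof}
Suppose that all essential classes are positive on all $H_Q$.

\emph{Step 1: There is an essential class on $m\ge11$ points.} By (R1), there is one on at least five points. Suppose that the largest possible number $m$ is at most $10$. Let $\beta\in\NE([m])$ be essential, and let $z_\ell$ tend to $\beta$.

Fix ordered quartets $Q,Q'$ in $[m]$. Embed the field of $z_\ell$ in an algebraic closure of $k(t)$ in two ways, sending the cross-ratio of $Q$, respectively $Q'$, to $t$. After M\"obius transformations, the two copies of $z_\ell$ glue to a configuration on the set $I$ obtained from two copies of $[m]$ by identifying $Q$ with $Q'$. Let $\iota_1,\iota_2$ be the inclusions. Since $\beta$ is positive on $H_Q$ and $H_{Q'}$, (P1) gives the bound needed in Lemma \ref{Lift}, with $Q_0$ the common quartet.

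Write the resulting class as $\alpha=\kappa^\sharp\beta'$, with $\beta'$ essential on at most $m$ points. Both classes $(\kappa\iota_j)^\sharp\beta'$ are positive multiples of $\beta$. So both maps $\kappa\iota_j$ are injective, hence bijective. The permutation $(\kappa\iota_2)^{-1}\kappa\iota_1$ takes $Q$ to $Q'$ and fixes $\beta$.

Thus the stabilizer of $\beta$ is $4$-transitive. By (R3), the degree of $\beta$ on a boundary divisor $\delta_J$ depends only on $|J|$, so $\beta$ is $S_m$-invariant. By (R2), averaging and duality, $\beta$ is a nonnegative combination of F-curves. These lie in $\mc B([m])$, a contradiction.

\emph{Step 2: A count of triangles.} Let $\beta$ be essential on $m\ge11$ points, and let injective configurations $z_\ell$ tend to $\beta$. Let $\omega$ be a primitive sixth root of unity. The map $x\mapsto1/(1-x)$ permutes $\infty,0,1$ cyclically and fixes $\omega$. Hence $T_\omega(a,b,c)$ depends only on the cyclic order of $a,b,c$.

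Enlarge $[m]$ by one label $(abc)$ for each cyclically ordered triple, and extend $z_\ell$ to these labels using $T_\omega$. Let $\Phi$ consist of the quartets $\{a,b,c,(abc)\}$. For an ordered pair $(a,b)$, let $\iota_{ab}$ fix $a,b$ and send every other $c$ to $(abc)$. The corresponding configuration is a M\"obius transform of $z_\ell$, namely $\omega z_\ell$ in a coordinate with $a=\infty$ and $b=0$.

Apply Lemma \ref{Lift} to the inclusion of $[m]$ and the maps $\iota_{ab}$, with any $Q_0\subset[m]$. Write $\alpha=\kappa^\sharp\beta'$ with $\beta'$ essential, and think of $\kappa$ as a coloring. By our assumption, $H_Q\cdot\alpha>0$ exactly when $Q$ has four colors. The points of $[m]$ have distinct colors, because $\beta$ is essential. Therefore $(abc)$ has the color of $a$, $b$ or $c$.

Say that $(a,b)$ \emph{keeps} $c$ if $(abc)$ has the color of $c$. In each cyclically ordered triangle, exactly one of the three arcs keeps the opposite vertex. If $(a,b)$ keeps two points, then $\iota_{ab}^\sharp\alpha\neq0$. It is then a positive multiple of $\beta$, so $\kappa\iota_{ab}$ is injective and $(a,b)$ keeps all $m-2$ other points. Call such an arc \emph{full}.

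For distinct $a,b,c$, the arcs $(a,b)$ and $(b,c)$ cannot both be full. So in the graph of full arcs, a vertex with both incoming and outgoing arcs lies on an isolated $2$-cycle. This graph is therefore bipartite, and there are six vertices with no full arc between them. They span $40$ cyclically ordered triangles, but only $30$ arcs, each keeping at most one point. This is a contradiction.
\end{proof}

\begin{proof}(of Proposition \ref{Constant})
Take $\beta$ essential with $H_{1234}\cdot\beta=0$. By (P3) and (P4), there are injective configurations $z_\ell=(\infty,0,1,\lambda_\ell,\dots)$ tending to $\beta$, with $\lambda_\ell\in k$.

Choose a $\QQ$-divisor $G$ that is positive on $\mc B([m])\setminus\{0\}$ and negative on $\beta$. The fiber of $\M_{[m]}\to\M_{\{1,2,3,4\}}$ over $0$ lies in the boundary, so $G$ is ample on it. By openness of ampleness, $G$ is ample on all but finitely many fibers. Since $G\cdot[z_\ell]<0$ for large $\ell$, we may pass to a subsequence on which $\lambda_\ell=\lambda$ is constant. Finally, the bound in (P1) shows that $H_{123j}\cdot\beta>0$ for some $j\ge5$, and we relabel so that $j=5$.
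\end{proof}

\section{Maps preserving constant cross-ratios}\label{Maps}

This section is elementary projective geometry. Proposition \ref{Seed} determines a map on a fixed finite set $\Sigma$, provided that finitely many quartets do not degenerate. Proposition \ref{Ring} passes from $\Sigma$ to arbitrary polynomial equations.

Let $K$ be a field containing $k$. Let $K'$ be a field containing an algebraically closed field $k'$ of characteristic zero. Moving and still quartets in $\PP^1(K)$ and $\PP^1(K')$ are defined using $k$ and $k'$, respectively. A \emph{circle} in $\PP^1(K')$ is a M\"obius transform of $\PP^1(k')$. A \emph{rational circle} is a M\"obius transform of $\PP^1(\QQ)$. Three distinct points lie on exactly one of each.

\begin{definition}
Let $S\subset\PP^1(K)$. A map $\chi:S\to\PP^1(K')$ is \emph{admissible} if it takes still quartets to still quartets. Put
$$\Sigma=\{\infty\}\cup\Bigl\{\frac{it+j}{jt+1}:i,j\in\{0,\dots,5\}\Bigr\}\subset\PP^1(\QQ(t)).$$
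This set contains $\infty,0,1,t$. A map $\Sigma\to\PP^1(K')$ is \emph{standard} if it has the form $f\mapsto g(f(\tau))$, with $g\in\PGL_2(K')$ and $\tau\in K'\setminus k'$.
\end{definition}

\subsection{From nondegeneracy to standard maps}
Fix $\lambda\in k\setminus\{0,1\}$. Put $\Omega_0=\{\infty,0,1,t\}\subset\PP^1(k(t))$. Obtain $\Omega_{j+1}$ from $\Omega_j$ by adding $T_\lambda(a,b,c)$ for all distinct $a,b,c\in\Omega_j$.

\begin{proposition}\label{Seed}
There is an $r$ with $\Sigma\subset\Omega_r$ and the following property. Let $\chi:\Omega_r\to\PP^1(K')$ be admissible and fix $\infty,0,1$, and suppose $\tau=\chi(t)\in K'\setminus k'$. If $\chi|_\Sigma$ is not standard, then there are $a,b,c\in\Omega_{r-1}$ whose images are distinct points of $\PP^1(k'(\tau))$, such that $\chi(T_\lambda(a,b,c))$ is one of these images.
\end{proposition}

\begin{proof}
Assume there is no such triple. Whenever $a,b,c$ have distinct images in $\PP^1(k'(\tau))$, the image of $T_\lambda(a,b,c)$ is then a fourth point of the circle through these images. In particular it lies in $\PP^1(k'(\tau))$. Every point used below is constructed from $\Omega_0$ by such steps, and the number of steps is bounded independently of $\chi$. This bound defines $r$.

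We claim that if $a,b,c$ have been constructed and have distinct images, then the harmonic conjugate of $c$ with respect to $a,b$ can be constructed, and its image is the corresponding harmonic conjugate. Choose coordinates in which $a=\chi(a)=\infty$, $b=\chi(b)=0$ and $c=\chi(c)=1$. We must show that $\chi(-1)=-1$.

\emph{Frames.} View $K'$ as an affine space over $k'$. Call $(x;u,v,w)$ a \emph{frame} if $x,x+u,x+v,x+w$ have been constructed and their images are finite and affinely independent.

Some $f\in\Omega_0$ has image $\phi\notin\PP^1(k')$. The image of $d=T_\lambda(0,1,f)$ has the form $\phi/(p\phi+q)$ with $p,q\in k'\setminus\{0\}$. Since $\phi$ is transcendental over $k'$, $(0;1,f,d)$ is a frame.

Let $\Lambda=\{\lambda^{\pm1},(1-\lambda)^{\pm1},(1-1/\lambda)^{\pm1}\}$. The group $U$ generated by $\Lambda$ contains $-1$. For $\mu\in\Lambda$, the point $p+\mu(q-p)$ is $T_\lambda$ of some ordering of $\infty,p,q$. So if $p,q$ have distinct finite images, its image is a third point of the affine line joining them. Consequently, the following operations, and those obtained by permuting $u,v,w$, take frames to frames:
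\begin{enumerate}
\item[(a)] multiply $u$ by an element of $U$;
\item[(b)] replace $v$ by $v+u$;
\item[(c)] replace $x$ by $x+u$.
\end{enumerate}
For (b), use (a) and $u+v=(1-\lambda)\frac{u}{1-\lambda}+\lambda\frac v\lambda$. For (c), apply (a) and (b) to $(x+u;-u,v-u,w-u)$, which has the same four points. The operations preserve the three-space spanned by the images. As written, they also preserve the plane spanned by the first three images. In particular, the images of $x,x+u,x+v,x+u+v$ are coplanar.

\emph{Parallelograms.} Call a frame $(x;u,v,d)$ \emph{planar} if it arises from $(0;1,f,d)$ by operations involving only $x,u,v$. For all planar frames, the images of $x,x+u,x+v$ span one fixed plane $\Pi$. The same operations applied to $(d;1,f,-d)$ show that the images of $x+d,x+d+u,x+d+v$ span a fixed plane $\Pi'$, and that $\chi(x)\notin\Pi'$. Pass to the projective completion of the three-space, where $\Pi\cap\Pi'$ is a line.

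The line through $\chi(x+d),\chi(x+d+u)$ meets $\Pi$ in a single point, which lies in $\Pi'$. It is coplanar with the line through $\chi(x),\chi(x+u)$, by the frame $(x;u,d,v)$. It is also coplanar with the line through $\chi(x+v),\chi(x+v+u)$, by the frame $(x+v;u,d-v,v)$. These last two lines are therefore parallel in the affine plane $\Pi\setminus\Pi'$. The same holds with $u,v$ exchanged.

Write $h(x)$ for $\chi(x)$, regarded as a vector in $\Pi\setminus\Pi'$ with origin $\chi(0)$. We have shown that for planar frames,
$$h(x+u+v)-h(x+v)=h(x+u)-h(x).$$
For $u\in U$ and $x\in U\cup\{0\}$, the frame $(x;u,f-x,d)$ is planar, and the left side is $h(f+u)-h(f)$. Hence $h(x+u)=h(x)+h(u)$. In particular,
$$h(-u)=-h(u)\ne0,\qquad h(1)=h(\lambda)+h(1-\lambda).$$

\emph{Two involutions.} The map $h\mapsto-h$ induces a projective involution of the circle $\PP^1(k')$. It fixes $\chi(b)=0$, and exchanges $\chi(u)$ with $\chi(-u)$ for $u\in\{1\}\cup\Lambda$. The pairs for $u=1,\lambda,1-\lambda$ are not all equal, since otherwise $h(1)\in\{0,\pm2h(1)\}$.

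Now exchange the roles of $a$ and $b$, using the coordinate $1/x$. This gives an involution that fixes $\infty$ and exchanges the same pairs. The two involutions agree at four points, so they are equal, and both are $x\mapsto-x$. This proves the claim.

\emph{Conclusion.} Return to the original coordinates. Call a constructed point $f\in\PP^1(\QQ(t))$ \emph{correct} if $\chi(f)=f(\tau)$. By the claim, harmonic conjugates of correct triples are correct. Harmonic conjugation, starting from $\infty,0,1$, produces all integers, then all $1/j$, and then all of $\PP^1(\QQ)$. So we can reach any given point on the rational circle through three correct points.

If $g\in\PGL_2(\QQ)$ fixes two rational points, then $g(f)$ lies on the rational circle through them and $f$. Such $g$ generate $\PGL_2(\QQ)$. Thus finitely many steps, independent of $\chi$, show that every point of $\Sigma$ is correct.
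\end{proof}

\subsection{From standard maps to ring homomorphisms}

\begin{proposition}\label{Ring}
Let $\chi:\PP^1(K)\to\PP^1(K')$ be admissible and fix $\infty,0,1$. Suppose that $f\mapsto\chi(f(s))$ is standard for some $s\in K\setminus k$. Let $u_1,\dots,u_r\in K\setminus\{0,1\}$. Suppose that for each $i$, the map $\chi$ is injective and preserves cross-ratios on the rational circle through $u_i$ and some two of $\infty,0,1$. Then:
\begin{enumerate}
\item The point $(\chi(u_i))_i\in(\PP^1)^r$ satisfies every equation over $\QQ$ satisfied by $(u_i)_i$.
\item If $K_0=\QQ(s,u_1,\dots,u_r)$ has transcendence degree one, then $\chi|_{K_0}$ is a field embedding.
\end{enumerate}
\end{proposition}

We first treat functions of degree at most one.

\begin{lemma}\label{Net}
Let $\chi:\PP^1(K)\to\PP^1(K')$ be admissible and fix $\infty,0,1$. Suppose $\tau=\chi(s)\in K'\setminus k'$. The following are equivalent.
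\begin{enumerate}
\item $\chi(f(s))=f(\tau)$ for all $f\in\Sigma$.
\item $\chi(q)=q$ and $\chi(qs)=q\tau$ for all $q\in\QQ$.
\item $\chi(f(s))=f(\tau)$ for all $f\in\PP^1(\QQ(t))$ of degree at most one.
\end{enumerate}
\end{lemma}

\begin{proof}(of Lemma \ref{Net})
By admissibility, $s\notin k$. Let $\PP^3$ be the projective space of $2\times2$ matrices. For $B\in\PP^3(k')$, let $B(\tau)\in\PP^1(K')$ be the class of the vector $B\binom\tau1$. Call $B\in\PP^3(\QQ)$ \emph{correct} if $\chi(B(s))=B(\tau)$.

Two distinct points of $\PP^3(k')$ have the same value at $\tau$ only if they have rank one and the same image. Call a plane $\operatorname{tr}(MB)=0$ \emph{general} if $M\in\operatorname{GL}_2(\QQ)$. Such a plane contains exactly one point of rank one with any given image, and these points form a smooth conic. So $B\mapsto B(\tau)$ is injective on a general plane, and takes its lines onto circles. This gives a rule:

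\smallskip
\emph{A rational point of a general plane is correct if it lies on two lines of that plane, each containing three correct points.}
\smallskip

\noindent Indeed, by admissibility $\chi(B(s))$ lies on the two corresponding circles, whose only common point is $B(\tau)$.

Assume (1), and consider the general plane of symmetric matrices. Its points $\left(\begin{smallmatrix}i&j\\j&1\end{smallmatrix}\right)$ with $0\le i,j\le5$ are correct. A rectangle of correct lattice points with at least six rows and columns can be enlarged by a row or column, because each new point lies on a coordinate line and a diagonal, each containing three old points. So all lattice points are correct. Every rational point of the plane lies on two lines containing infinitely many lattice points, and is therefore correct. This gives (2).

Assume (2), so that rational matrices that are singular or diagonal are correct. Let $B$ be invertible with both off-diagonal entries nonzero. Together with the line of diagonal matrices, it spans a general plane. All but finitely many lines joining $B$ to a rational point of the conic meet the conic in two rational points and the diagonal line in a third. So $B$ is correct.

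The remaining points lie in two fixed planes. Through any of them, choose a general plane, and two rational lines in it contained in neither fixed plane. The rule gives (3). Clearly (3) implies (1).
\end{proof}

\begin{proof}(of Proposition \ref{Ring})
By Lemma \ref{Net}, $\chi$ is the identity on $\PP^1(\QQ)$. Put
$$\mc U=\{x\in K^\times:\chi(x)\ne0,\infty,\text{ and }\chi(qx)=q\chi(x)\text{ for all }q\in\QQ\},$$
and $\mc G=\{x\in\mc U:\chi(x)\notin k'\}$. By the same lemma, $s\in\mc G$, the set $\mc G$ is stable under $\PGL_2(\QQ)$, and $\chi|_{\mc G}$ is equivariant. Applying the lemma to $w\mapsto\chi(xw)/\chi(x)$ at the point $y/x$ gives
\begin{equation}\label{Add}
x,y\in\mc U,\ \ \frac{\chi(y)}{\chi(x)}\notin k'\quad\Longrightarrow\quad x+y\in\mc U,\ \ \chi(x+y)=\chi(x)+\chi(y).
\end{equation}

\emph{Addition.} Let $R$ be the $\QQ$-vector space of finite sums $x=\sum x_i$ with $x_i\in\mc U$. The elements $1/(s-j)\in\mc G$, for $j\in\mathbb Z$, have $k'$-linearly independent images. So all but finitely many of them have image outside the $k'$-span of $1$ and the $\chi(x_i)$. For such an element $w$, repeated use of \eqref{Add} gives
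$$w+x\in\mc G,\qquad\chi(w+x)=\chi(w)+\textstyle\sum\chi(x_i).$$
Hence $\varphi(x)=\sum\chi(x_i)$ is a well-defined $\QQ$-linear map $R\to K'$, and $\mc G$ spans $R$. If $\varphi(x)\ne0$, then \eqref{Add}, applied to $w+x$ and $-w$, shows that
\begin{equation}\label{Agree}
x\in\mc U\quad\text{and}\quad\chi(x)=\varphi(x).
\end{equation}

\emph{Multiplication.} For $x\in\mc G$, use Hua's identity in the form
$$\frac1x-\frac1{x+1}=\frac1{x^2+x}.$$
By \eqref{Agree}, the left side lies in $\mc G$, and hence so does $x^2+x$. It follows that $x^2\in R$ and $\varphi(x^2)=\varphi(x)^2$. If $x,y\in\mc G$, then at least one of $x\pm y$ lies in $\mc G$. Squaring it gives $xy\in R$ and $\varphi(xy)=\varphi(x)\varphi(y)$. Thus $R$ is a ring and $\varphi$ is a homomorphism.

\emph{Part} (1): Choose $g_i\in\PGL_2(\QQ)$ taking the two given points among $\infty,0,1$ to $\infty,0$. Replacing $\chi$ by $g_i\chi g_i^{-1}$ changes neither $\mc G$ nor $\chi|_{\mc G}$, and so changes neither $R$ nor $\varphi$. The point $g_iu_i$ lies in the set $\mc U$ of this new map. So $g_iu_i\in R$ and $\varphi(g_iu_i)=g_i\chi(u_i)$. Thus $(u_i)_i$ is an $R$-point of $(\PP^1)^r$, whose image under $\varphi$ is $(\chi(u_i))_i$.

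\emph{Part} (2): The domain $R_0=\QQ[s,g_1u_1,\dots,g_ru_r]$ has dimension one and $\varphi(s)$ is transcendental. So $\varphi$ is injective on $R_0$. For nonzero $x\in R_0$, one of $x$ and $sx$ lies in $\mc G$, whence $1/x\in R$. Therefore $K_0\subset R$, and $\chi=\varphi$ on $K_0$ by \eqref{Agree}.
\end{proof}

To use these results with finitely many marked points, we need compactness. By a \emph{finite condition} on $\chi$ we mean a Boolean combination of statements about finitely many of its values, each of which is either an equation over $\QQ$ or says that a quartet is moving. Being standard on a given copy of $\Sigma$ is an example.

\begin{lemma}\label{Compact}
Suppose that a finite condition holds for all admissible maps on $\PP^1(K)$, with all targets $k'\subset K'$. Then there is a finite $S\subset\PP^1(K)$ such that it holds for all admissible maps on $S$.
\end{lemma}

\begin{proof}
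Otherwise, choose a counterexample for each sufficiently large finite $S$. Take their ultraproduct along an ultrafilter containing $\{S:x\in S\}$ for every $x\in\PP^1(K)$. This is an admissible map on $\PP^1(K)$ that violates the condition.
\end{proof}

\section{A nef divisor detecting standard maps}\label{Divisor}

Let $C_\Sigma\subset\M_\Sigma$ be the curve traced by the inclusion $\Sigma\subset\PP^1(k(t))$. It is defined over $\QQ$. In this section, $H$ denotes $H_Q$ for $Q=\{\infty,0,1,t\}\subset\Sigma$.

\begin{proposition}\label{Detect}
There are a finite extension $K_1$ of $k(t)$, a finite set $S\subset\PP^1(K_1)$ containing $\Sigma$, and a nef $\QQ$-divisor $E$ on $\M_S$, such that:
\begin{enumerate}
\item $E$ has degree zero on the curve traced by the inclusion $S\subset\PP^1(K_1)$;
\item $E\cdot C\ge H\cdot C$ for every curve $C$ whose image in $\M_\Sigma$ is not contained in $C_\Sigma$.
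\end{enumerate}
\end{proposition}

We will use the following two lemmas.

\begin{lemma}\label{Proper}
There are a finite set $I\supset\Sigma$ and a set $\Phi$ of quartets in $I$ with the following property. Let $\mc N$ be the closed cone generated by the $\Phi$-still configurations. Let $\mc C$ be the closed cone generated by those that are not standard on $\Sigma$. Then $\mc C\ne\mc N$.
\end{lemma}

\begin{proof}
Take $m,\lambda,\beta,z_\ell$ from Proposition \ref{Constant}, and $r$ from Proposition \ref{Seed}. Let $\Phi$ be the set of still quartets in $\Omega_r$. For each ordered moving quartet $(a,b,c,d)$ in $\Omega_{r-1}$, add $m-5$ new labels to $\Omega_r$, and call the resulting set $I$. Each such quartet gives a map $\iota:[m]\to I$, sending $1,\dots,5$ to $a,b,c,T_\lambda(a,b,c),d$ and the rest to its new labels.

For each $\iota$, embed the field of $z_\ell$ in an algebraic closure of $k(t)$, sending $z_\ell(5)$ to the cross-ratio of $(a,b,c,d)$. Then move $\infty,0,1$ to $a,b,c$. These copies extend the inclusion of $\Omega_r$ to a $\Phi$-still configuration $x_\ell$ on $I$. Since $H_{1235}\cdot\beta>0$, every value of $x_\ell$ has degree at most a constant times $\deg t$. Lemma \ref{Lift} gives an extremal $\alpha\in\mc N$ with $H\cdot\alpha>0$ and $\iota^\sharp\alpha\in\RR_{\ge0}\beta$ for every $\iota$.

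Suppose $\alpha\in\mc C$. By (P4), a sequence of nonstandard $\Phi$-still configurations $x$ tends to $\alpha$. Eventually $H\cdot[x]>0$, so we can normalize $x$ to fix $\infty,0,1$ and put $\tau=x(t)$. Let $a,b,c$ be given by Proposition \ref{Seed}. Some $d\in\Omega_0$ has its value off the circle through the values of $a,b,c$. Then $(a,b,c,d)$ is moving in $x$, hence also in $\Omega_r$, and it has an associated map $\iota$.

The configuration $x\iota$ is not injective. Its cross-ratio on $\{1,2,3,5\}$ is a nonconstant element of $k(\tau)$. Thus
$$\iota^\sharp[x]\in\mc B([m]),\qquad H_{1235}\cdot\iota^\sharp[x]\ge\deg\tau=H\cdot[x].$$
Pass to a subsequence with the same $\iota$. In the limit, $\iota^\sharp\alpha$ is a nonzero element of $\mc B([m])$. This is impossible, as $\beta$ is essential.
\end{proof}

\begin{lemma}\label{Relative}
Let $f:M\to X$ and $\pi:M\to X'$ be morphisms of projective schemes over $k$. Let $F$ be the pullback of an ample divisor on $X$. Let $D$ and $A'$ be $\QQ$-divisors on $X'$, with $A'$ ample, and let $W\subset X'$ be closed. Suppose $\pi^*D\cdot C\ge0$ for all curves $C$ with $F\cdot C=0$ and $\pi(C)\not\subset W$. Then for $N\gg0$,
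$$(\pi^*(D+A')+NF)\cdot C\ge0\quad\text{for all curves $C$ with }\pi(C)\not\subset W.$$
\end{lemma}

\begin{proof}
Replace $M$ by its image in $X\times X'$, so that $\pi^*A'$ is $f$-ample. Let $V\subset M$ be a subvariety with $\pi(V)\not\subset W$. By spreading out, $\pi^*D$ is nonnegative on the curves of the geometric generic fiber of $V\to f(V)$ that do not map into $W$. By (R4), $\pi^*(D+A')$ is big on that fiber. So $\pi^*(D+A')+NF$ is big on $V$ for $N\gg0$. It is then nonnegative on all curves of $V$ not contained in some proper closed subset. Conclude by Noetherian induction.
\end{proof}

\begin{proof}(of Proposition \ref{Detect})
Take $I,\Phi,\mc C,\mc N$ from Lemma \ref{Proper}.

\emph{Step 1: A configuration of small degree.} Choose a $\QQ$-divisor $G_0$ that is at least $A$ on $\mc C$, and is negative somewhere on $\mc N$. By (P3), $\mc N\cap H^\perp\subset\mc C$. So there is a least $s_0>0$ such that $G_0+s_0H$ is nonnegative on $\mc N$. Put $\eta=1/(4+24|I|)$, choose a rational $s\in(s_0,s_0+\eta)$, and let $G=G_0+sH$. For some rational $\epsilon>0$,
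\begin{equation}\label{Bounds}
G\ge A\ \text{ on }\mc C,\qquad G\ge4\epsilon A\ \text{ on }\mc N.
\end{equation}
Since $s-\eta<s_0$, there is a $\Phi$-still configuration $z:I\to\PP^1(K_1)$ with $G\cdot[z]<\eta H\cdot[z]$. By \eqref{Bounds}, it is standard on $\Sigma$. We may assume $k(t)\subset K_1$ and that $z|_\Sigma$ is the inclusion.

\emph{Step 2: M\"obius copies.} For any four distinct points $a,b,c,u$, there is a M\"obius involution exchanging $a$ with $b$, and $c$ with $u$. Let $\Gamma$ consist of the identity and all such involutions with $a,b\in\{\infty,0,1\}$, $c\in\Omega_0$, and $u$ a value of $z$. Then $|\Gamma|\le1+6|I|$.

Let $S_0\subset\PP^1(K_1)$ be the set of all values of the configurations $gz$, for $g\in\Gamma$. Let $C_0\subset\M_{S_0}$ be the curve it traces. The maps $gz:I\to S_0$ give a morphism $\pi:\M_{S_0}\to\prod_{g\in\Gamma}\M_I$. Let $G^+$ and $A^+$ be the sums of the pullbacks of $G$ and $A$ from the factors. Regard $H$ as pulled back from the identity factor. Since $[gz]=[z]$, the divisor
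$$E_0=G^+-\theta H,\qquad\theta=|\Gamma|\frac{G\cdot[z]}{H\cdot[z]}<\frac14,$$
has degree zero on $C_0$.

\emph{Step 3: Rigidity.} We claim there is a finite $S$, with $S_0\subset S\subset\PP^1(K_1)$, for which the following holds. If $\chi$ is an admissible configuration on $S$ and
\begin{equation}\label{Small}
G^+\cdot[\chi]<\tfrac12H\cdot[\chi],
\end{equation}
then $\chi|_{S_0}$ is injective and traces a Galois conjugate of $C_0$.

Put $e=H\cdot[\chi]$. Every $\chi gz$ is $\Phi$-still, so $e>0$, and we may assume $\chi$ fixes $\infty,0,1$. By \eqref{Bounds} and \eqref{Small}, any $\chi gz$ having a cross-ratio of degree at least $e/2$ is standard on $\Sigma$. This applies to $g=1$.

Let $u\notin\{\infty,0,1\}$ be a value of $z$. Write $\{\infty,0,1\}=\{a,b,c_0\}$ with $\chi(u)\ne a,b$. In a coordinate with $a=\infty$ and $b=0$, the function $\chi(t)/\chi(c_0)$ has degree $e$. So $\chi(u)/\chi(c)$ has degree at least $e/2$ for $c=c_0$ or $c=t$. Let $g\in\Gamma$ be the corresponding involution. The points $a,b,c,u$ are values of $gz$, so $\chi g$ is standard on $\Sigma$.

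The rational circle through $a,b,c$ consists of functions of degree at most one in $t$. By Lemma \ref{Net}, $\chi g$ is injective and preserves cross-ratios on it. Hence the same is true of $\chi$ on the rational circle through $a,b,u$.

We have deduced from \eqref{Small} that $\chi$ is standard on certain copies of $\Sigma$ in $S_0$, a finite condition. Suppose for the moment that $\chi$ is defined and admissible on all of $\PP^1(K_1)$. Then this condition gives the hypotheses of Proposition \ref{Ring}(2). So $\chi$ is an embedding of the field $K_0$ generated over $\QQ$ by the finite values of $z$.

As $S_0\subset\PP^1(K_0)$, the point $\chi|_{S_0}$ then lies on the curve over $\QQ$ obtained as the closure of the point $(x)_{x\in S_0}$ in $(\PP^1)^{S_0}$. This is also a finite condition. By Lemma \ref{Compact}, the implication holds for admissible maps on some finite $S$. Since $\chi(t)\notin k$, the point is generic on that curve, proving the claim.

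\emph{Step 4: Nefness.} Pull everything back to $\M_S$. Let $F$ be the sum of the $H_Q$ over the still quartets in $S$. Let $W$ be the image under $\pi$ of the union of the conjugates of $C_0$.

Suppose $F\cdot C=0$ and $\pi(C)\not\subset W$. The configurations $x^v$ of (P2) are admissible, and by Step 3 none satisfies \eqref{Small}. Therefore
$$E_0\cdot C\ge\tfrac12G^+\cdot C\ge2\epsilon A^+\cdot C.$$
Lemma \ref{Relative} gives an integer $N$ such that $(E_0+NF)\cdot C\ge\epsilon A^+\cdot C\ge\epsilon H\cdot C$ whenever $\pi(C)\not\subset W$. If $\pi(C)\subset W$, then $E_0\cdot C=0$ and $C$ maps into $C_\Sigma$. So $E=(E_0+NF)/\epsilon$ has the required properties.
\end{proof}

\section{Nef divisors from arbitrary varieties}\label{Universal}

We first prove an inequality for subvarieties of $(\PP^1)^r$, from which Theorem \ref{Main} follows. We then pass to $\M_g$.

\subsection{Genus zero}

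\begin{proposition}\label{Cut}
Let $W\subset(\PP^1)^r$ be a subvariety over $k$ whose coordinate functions $y_1,\dots,y_r$ are distinct and nonconstant. Let $\widetilde W$ be the union of its Galois conjugates. There are a finite set $V$, a morphism $\rho:\M_V\to(\PP^1)^r$ given by cross-ratios, a subvariety $Z\subset\M_V$, and a nef divisor $P$, such that:
\begin{enumerate}
\item $\rho$ maps $Z$ generically finitely onto $W$, and $P|_Z\equiv0$;
\item $P\cdot C\ge\rho^*\mc O(1,\dots,1)\cdot C$ for every curve $C$ with $\rho(C)\not\subset\widetilde W$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $K$ be an algebraic closure of $k(W)$, and put $V_0=\{\infty,0,1,y_1,\dots,y_r\}$. Let $\mc Q$ be the set of ordered moving quartets in $V_0$. Take $K_1,S,E$ from Proposition \ref{Detect}. For $Q\in\mc Q$, embed $K_1$ in $K$ over $k$, sending $t$ to the cross-ratio of $Q$. Composing with a M\"obius transformation gives an injection $j_Q:S\to\PP^1(K)$ taking $(\infty,0,1,t)$ to $Q$.

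Let $\chi$ be an admissible map on $\PP^1(K)$ fixing $\infty,0,1$. We claim:

\smallskip
$(*)$ \emph{Suppose that some $\chi(y_i)$ is not in $\PP^1(k')$, and that $\chi j_Q$ is standard on $\Sigma$ whenever $\chi(Q)$ is moving. Then $(\chi(y_i))_i$ lies on $\widetilde W$.}
\smallskip

Say $\chi(y_1)\notin\PP^1(k')$. Taking $Q=(\infty,0,1,y_1)$ shows that we may use $s=y_1$ in Proposition \ref{Ring}. Given $i$, write $\{\infty,0,1\}=\{a,b,c\}$ with $\chi(y_i)\ne a,b$. At least one of $(a,b,y_i,c)$ and $(a,b,y_i,y_1)$ has moving image, and so belongs to $\mc Q$. By Lemma \ref{Net}, $\chi$ is injective and preserves cross-ratios on the rational circle through $a,b,y_i$. Now $(*)$ follows from Proposition \ref{Ring}(1).

By Lemma \ref{Compact}, choose a finite $V\subset\PP^1(K)$, containing $V_0$ and all $j_Q(S)$, such that $(*)$ holds for admissible maps on $V$. Let $\rho$ be given by the cross-ratios of $(\infty,0,1,y_i)$. Let $Z$ be the closure of the $K$-point of $\M_V$ defined by $V$. It maps onto $W$, and has the same dimension.

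Let $E_Q$ be the pullback of $E$ along the forgetful map associated to $j_Q$. Let $F$ be the sum of the $H_{Q'}$ over the still quartets $Q'$ in $V$. Then $P_0=F+\sum_{Q\in\mc Q}E_Q$ is nef. Each of these forgetful maps takes $Z$ onto the curve of Proposition \ref{Detect}(1), so $P_0|_Z\equiv0$.

For $J\subset\mc Q$, let $M_J\subset\M_V$ be the closed set mapping into $C_\Sigma$ under the forgetful maps associated to $j_Q|_\Sigma$ for all $Q\in J$. Put $F_J=F+\sum_{Q\notin J}H_Q$. Consider a curve $C\subset M_J$ with $F_J\cdot C=0$. Let $\chi=x^v$, where $v$ is the component on which $\infty,0,1$ have distinct values, normalized to fix these points. Then $\chi$ is admissible, and $\rho|_C$ is given by the $\chi(y_i)$.

If $\chi(Q)$ is moving, then $Q\in J$ and $C$ dominates $C_\Sigma$. The component $v$ is the one that survives in $\M_\Sigma$, so $\chi j_Q$ is standard on $\Sigma$. By $(*)$, either $\rho(C)$ is a point or $\rho(C)\subset\widetilde W$.

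Apply Lemma \ref{Relative} on $M_J$, with $A'=\mc O(1,\dots,1)$ and $D=-2A'$. It gives an integer $N$, which we take independent of $J$, such that $NF_J\cdot C\ge\rho^*A'\cdot C$ for all curves $C\subset M_J$ with $\rho(C)\not\subset\widetilde W$.

Finally, given any curve $C$, take the largest $J$ with $C\subset M_J$. Proposition \ref{Detect}(2) gives $P_0\cdot C\ge F_J\cdot C$. So $P=NP_0$ works, where we enlarge $N$ to clear denominators.
\end{proof}

\begin{proof}(of Theorem \ref{Main})
We may assume $\dim Y>0$. Choose very ample divisors $L_j$ forming a basis of $N^1(Y)_{\QQ}$, and use them to embed $Y$ in $\prod_j\PP^{d_j}$. The finite map
$$\prod_j(\PP^1)^{d_j}\longrightarrow\prod_j\operatorname{Sym}^{d_j}\PP^1=\prod_j\PP^{d_j}$$
pulls each hyperplane class back to the sum of the point classes in the corresponding factors. Let $W$ be a component of the inverse image of $Y$ that dominates $Y$. Delete constant and repeated coordinates, and apply Proposition \ref{Cut}. Let $\nu$ be the composite $Z\to W\to Y$.

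There are rational linear forms $a_i$ such that $L$ pulls back to $\mc O(a_1(L),\dots,a_r(L))$ on $W$. Put
$$D_L=\rho^*\mc O(a_1(L),\dots,a_r(L)),\qquad\|L\|=\max_i|a_i(L)|.$$
Part (1) is immediate, and restriction to $Z$ gives one implication in (2).

Conversely, let $L$ be nef and $N\ge\|L\|$. Galois conjugation preserves multidegrees of curves in $(\PP^1)^r$. So $D_L\cdot C\ge0$ whenever $\rho(C)\subset\widetilde W$. For every other curve, Proposition \ref{Cut}(2) gives $(D_L+NP)\cdot C\ge0$. Since $P$ is nef, this proves (2).

By (2), the transpose maps $\NE(\M_{0,n})\cap P^\perp$ into $\NE(Y)$. By (1), this face contains the image of $\NE(Z)$, which maps onto $\NE(Y)$ by (R5). This proves (3).
\end{proof}

\subsection{Passing to $\M_g$}
Let $f$ be a function on subsets of $I$, with $f(\emptyset)=0$ and $f(J)=f(J^c)$. Put
$$D(f)=\sum_if(\{i\})\psi_i-\sum f(J)\delta_J,$$
where the second sum runs over boundary divisors. Every divisor class has this form. Intersecting with F-curves shows that $D(f)\cdot\kappa^\sharp\alpha=D(f\circ\kappa^{-1})\cdot\alpha$.

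\begin{proof}(of Theorem \ref{Genus})
Label the points $0,\dots,n-1$, and choose distinct primes $p_1,\dots,p_{n-1}$. For an integer $u$, put $\sigma(u)=\{i:p_i\nmid u\}$. Choose positive integers $w_0,\dots,w_{n-1}$ such that $\sigma(w_i)=\{i\}$ for $i\ge1$, and such that $g=\sum w_i$ is divisible by every $p_i$. Attaching $w_i$ points at the $i$-th point gives $\M_{0,n}\to\M_{0,g}$. By (R6), it suffices to extend each nef $\QQ$-divisor $D(f)$ to an $S_g$-invariant nef $\QQ$-divisor.

For $J\subset[g]$, put $\tilde f(J)=f(\sigma(|J|))$. For $1\le i<j<n$, let $e_{ij}(J)$ be $1$ if $\sigma(|J|)$ meets $\{i,j\}$, and $0$ otherwise. Then $D(\tilde f)$ restricts to $D(f)$. The restriction of $D(e_{ij})$ is pulled back from $\M_{\{0,i,j\}}$, and so vanishes. We show that $D(\tilde f)+N\sum D(e_{ij})$ is nef for $N\gg0$.

By (P2), we need only test classes $\gamma=\kappa^\sharp[x]$, where $\kappa:[g]\to I$ is surjective and $x$ is an injective configuration. There are finitely many $\kappa$, so fix one. Put $T_i=\{a\in I:p_i\nmid|\kappa^{-1}(a)|\}$ and $T=\bigcup T_i$. No $T_i$ has exactly one element.

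The pullback of $D(e_{ij})$ to $\M_I$ comes from $\M_{T_i\cup T_j}$. There it is the ample class $\sum\psi_a-\sum\delta_J$ plus an effective sum of boundary divisors. So $D(e_{ij})\cdot\gamma$ is nonnegative, and a fixed multiple of it bounds the degrees of the cross-ratios of $x$ within $T_i\cup T_j$. The pullback of $D(\tilde f)$ comes from $\M_T$, so we may assume $|T|\ge4$.

Suppose the nonempty $T_i$ are pairs with a common element $a_0$. Let $\kappa'(i)$ be the other element of $T_i$. Put $\kappa'(i)=a_0$ if $i=0$ or $T_i=\emptyset$. Then $D(\tilde f)\cdot\gamma=D(f)\cdot[x\kappa']\ge0$.

In the remaining cases, it suffices to bound the degrees of the values of $x$ on $T$, in some coordinate, by a fixed multiple of $\sum D(e_{ij})\cdot\gamma$. If some $T_i$ has at least three elements, put three of them at $\infty,0,1$, and the bound is immediate.

Otherwise two of the $T_i$ are disjoint pairs. Normalize their values to $\{\infty,0\}$ and $\{1,d\}$, so that $\deg d$ is bounded. Let $\{u,u'\}$ be the values on another pair. If it meets one of the first two, its cross-ratio with the other gives the bound. If not, then
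$$u'=\xi u,\qquad(u-1)(u'-d)=\mu(u'-1)(u-d),$$
where $\xi,\mu\ne0,1$ are cross-ratios of bounded degree. This is a quadratic equation for $u$ with nonzero leading coefficient $\xi(1-\mu)$. It bounds the poles of $u$, and hence $\deg u$ and $\deg u'$.
\end{proof}

\section{Examples}\label{Examples}

Pullback along a forgetful map identifies $\operatorname{Nef}(\M_{0,n})$ with a linear section of $\operatorname{Nef}(\M_{0,n+1})$. Since that map has a section, each example below persists for all larger $n$.

\subsection{A nef cone that is not semialgebraic}\label{Nine}
Choose a smooth plane cubic over $k$, with a flex as origin, and nine points on it that are linearly independent in the group law. Let $Y$ be the blowup of $\PP^2$ at these points. It has infinitely many $(-1)$-curves, which span isolated extremal rays of $\NE(Y)$. So $\operatorname{Nef}(Y)$ is not semialgebraic.

Duals, linear sections, projections and closures of semialgebraic cones are semialgebraic. By Theorems \ref{Main} and \ref{Genus}, $\operatorname{Nef}(\M_{0,n})$ is not semialgebraic for large $n$, and $\operatorname{Nef}(\M_g)$ is not semialgebraic for some $g$. No finite system of polynomial inequalities can replace the F-conjecture.

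\subsection{A nef divisor with no basepoint free multiple}
On the same surface, $L=-K_Y$ is nef, and the only effective divisors numerically proportional to $L$ are multiples of the cubic. The $\QQ$-divisor $D=D_L+NP$ is nef for large integers $N$.

If a multiple of $D$ were basepoint free, its restriction to $Z$ would give a family of effective divisors covering $Z$. Their pushforwards would cover a dense subset of $Y$ and be numerically proportional to $L$, which is impossible. Thus no construction of basepoint free divisors, including conformal blocks, Gromov-Witten classes and their pushforwards, can produce the whole nef cone.

\subsection{Nef thresholds of large degree}
Let $Y$ be the $d$-th power of an elliptic curve without complex multiplication. Its nef cone is the cone of positive semidefinite symmetric $d\times d$ matrices. Let $L$ be a rational symmetric matrix with irreducible characteristic polynomial, and let $L_0$ be the identity. For $s$ in a bounded interval and a large integer $N$, the class $D_L+NP-sD_{L_0}$ is nef exactly when $s$ is at most the least eigenvalue of $L$. That eigenvalue has degree $d$ over $\QQ$.

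\section{Two related questions}

\subsection{Contractions}
We have shown that $P$ is nef, but not that it is semiample. Can it be chosen basepoint free, so that $Z$ lies in a fiber of a morphism whose relative Mori cone maps onto $\NE(Y)$?

\subsection{The number of points}
Our argument gives no explicit bound on $n$. The nef cone of $\M_{0,n}$ is polyhedral for $n\le8$ \cite{KM,FM}. What is the least $n$ for which it is not?

\end{document}
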